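\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pb}{P_{\mathrm{bit}}}
\newcommand{\PB}{P_{\mathrm{block}}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Var}{\mathrm{Var}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Rare events, doubly transitive codes and erasure capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2016, Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke showed that doubly transitive codes have a vanishing bit-error probability on the erasure channel at all rates below capacity. Shannon's theorem asks for more, namely the recovery of the whole codeword. This was obtained for Reed-Muller and BCH codes from their special structure, but it remained open in general, for instance for quadratic residue codes. In this paper, we prove that every family of doubly transitive binary linear codes achieves the capacity of the erasure channel under block decoding. The proof rests on a new theorem about the Boolean cube: an increasing event of probability $e^{-k}$ becomes almost certain after fixing $k^{O(1)}$ coordinates and raising the density slightly. Together with a localization lemma for random subspaces, it shows that block decoding can only fail if an invariant code of nearly the same rate contains a word of polylogarithmic weight. We then rule out such codes by a new lower bound on the distance of doubly transitive codes. We also derive consequences for weight enumerators, for the binary symmetric channel and for cyclic codes of prime length.
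\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Coding problem}

Shannon's coding theorem \cite{Shannon} says that messages can be recovered from a noisy channel with vanishing error probability at any rate below the capacity. The binary erasure channel erases each coordinate independently with probability $\epsilon$. Its capacity is $1-\epsilon$, and random linear codes attain it.

Whether the classical algebraic codes do as well is an old question. An unexpected answer was given in \cite{KKMPSU}: if the automorphism group of a code is doubly transitive, then below capacity almost all erased bits can be recovered. Symmetry thus controls the error of a single bit. The step from one bit to the whole codeword is a separate problem. It has been solved family by family, with a larger group, a very large distance or estimates on weights. It is also the step that is left open for the entropy extraction method of Abbe, Sandon, Shashkov and Viazovska \cite{ASSV}. We show here that on the erasure channel, double transitivity is enough for this step too.

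We first fix the notation. A code is a subspace $C\subseteq\F_2^n$. Its rate is $R(C)=\dim(C)/n$, and its distance $d(C)$ is the least weight of a nonzero word. For $E\subseteq[n]$, let $\F_2^E$ be the space of vectors supported in $E$. When the coordinates in $E$ are erased, the set of bits that cannot be recovered is
\[K(E):=\bigcup\{\supp(c)\mid c\in C\cap\F_2^E\}.\]
Let $E_\epsilon$ contain each coordinate independently with probability $\epsilon$.
\begin{itemize}
\item The \textbf{\textit{bit-error probability}} is $\Pb(C,\epsilon):=\max_{i\in[n]}\pp(i\in K(E_\epsilon))$.
\item The \textbf{\textit{block-error probability}} is $\PB(C,\epsilon):=\pp(K(E_\epsilon)\neq\emptyset)$.
\end{itemize}
Clearly $\Pb\le\PB\le n\Pb$ and $\PB(C,\epsilon)\ge\epsilon^{d(C)}$.

\begin{definition}[Codes that achieve capacity]
Let $(C_j)$ be codes of lengths $n_j\to\infty$ whose rates converge to $R$.
\begin{itemize}
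\item They achieve the erasure capacity in the weak sense if $\Pb(C_j,\epsilon)\to0$ for every $\epsilon<1-R$.
\item They achieve it in the strong sense if $\PB(C_j,\epsilon)\to0$ for every $\epsilon<1-R$.
\end{itemize}
\end{definition}

\section{Doubly transitive codes}

\begin{definition}
Let $G$ be a group of permutations of $[n]$. A code is $G$-invariant if every element of $G$ maps it to itself. It is doubly transitive if it is invariant under a group that acts transitively on the ordered pairs of distinct coordinates.
\end{definition}

The main examples are the following \cite{MS}.
\begin{itemize}
\item \emph{Affine-invariant codes} have coordinates $\F_{2^m}$ and are invariant under the maps $x\mapsto ax+b$, $a\ne0$. They include Reed-Muller (RM) codes, extended primitive narrow-sense BCH codes and binary lifted codes \cite{GKS}.
\item \emph{Extended quadratic residue (QR) codes} have length $q+1$ for a prime $q\equiv\pm1\pmod 8$. They have rate $1/2$ and are invariant under $PSL_2(q)$. The case $q=23$ is the Golay code.
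\item \emph{Projective geometry codes} are invariant under $PSL_d(2^a)$ acting on the points of a projective space.
\end{itemize}
See \cite{IU} for a review of the other families.

For these codes the bit-error probability below capacity is at most $n^{-c}$, where the known exponent $c$ tends to $0$ as the rate approaches capacity. This is too weak for a union bound. The next remark describes a way in which block decoding could really fail.

\begin{remark}\label{obstruction}
Let $C\subseteq C'$ be invariant under a transitive group, and suppose that $C'$ has a word of weight $w$. A greedy choice gives at least $n/w^2$ images of this word with disjoint supports. If $\epsilon^wn/w^2$ is much larger than $1+\dim(C'/C)$, then $E_\epsilon$ is likely to contain more than $\dim(C'/C)$ of them. A nonempty sum of these lies in $C$, so decoding fails. Thus a word of logarithmic weight in a slightly larger code can destroy block decoding, however large $d(C)$ is.
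\end{remark}

\section{Main result}

We show that a light word in a slightly larger code is the only possible obstruction, and that it never occurs for doubly transitive codes.

\begin{theorem}\label{main}
Fix $0<\epsilon<\epsilon'<1$.
\begin{enumerate}
\item {\bf(Invariant supercode)} There is $A=A(\epsilon,\epsilon')$ with the following property. Let $C$ be invariant under a transitive group $G$, and suppose that $\Pb(C,\epsilon)\ge e^{-k}$ with $k\ge2$. Then there is a nonzero $G$-invariant code $C'\supseteq C$ with
\[d(C')\le k^A\qquad\text{and}\qquad R(C')\le R(C)+k^A\,\Pb(C,\epsilon').\]
\item {\bf(Distance bound)} Let $(C_j)$ be nonzero doubly transitive codes of lengths $n_j\to\infty$ with $\limsup R(C_j)<1$. Then
\[\frac{\log d(C_j)}{(\log n_j)^{1/10}}\to\infty.\]
\item {\bf(Strong capacity)} If moreover $\limsup R(C_j)<1-\epsilon$, then
\[\PB(C_j,\epsilon)=e^{-\Theta(d(C_j))}\to0.\]
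\end{enumerate}
\end{theorem}

In particular, QR codes and all affine-invariant codes achieve the erasure capacity in the strong sense. The classification of finite doubly transitive groups enters only in part (2), to list the cases. It is not needed for QR codes or for affine-invariant codes.

The following consequences are proved in Section~\ref{sec:three}.

\begin{corollary}\label{cor:main}
Let $(C_j)$ be doubly transitive codes of lengths $n_j\to\infty$ and rates converging to $R\in(0,1)$.
\begin{enumerate}
\item For $\epsilon<R$, with probability tending to $1$, the restriction of a uniform codeword to $E_\epsilon$ is exactly uniform.
\item For $0<z<2^{1-R}-1$, we have $\sum_{c\in C_j\setminus\{0\}}z^{|\supp(c)|}\to0$.
\item The block-error probability tends to $0$ on the binary symmetric channel with any error parameter $\delta<\frac12-\sqrt{2^{-R}(1-2^{-R})}$.
\end{enumerate}
\end{corollary}

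Part (1) of Theorem~\ref{main} needs only transitivity, so it also applies to smaller groups.

\begin{corollary}\label{cor:cyclic}
Let $n_j\to\infty$ be primes modulo which $2$ has order $n_j^{1-o(1)}$. Let $C_j$ be any nonzero cyclic codes of length $n_j$ with converging rates and $\log d(C_j)/\log\log n_j\to\infty$. Then $(C_j)$ achieves the erasure capacity in the strong sense.
\end{corollary}

\subsection{Combinatorial result: boosting rare events}

The main tool does not involve codes. A family $\A$ of subsets of $[n]$ is \emph{increasing} if it is closed under taking supersets.

\begin{theorem}[Rare event boosting]\label{boost}
For all $0<\epsilon_0<\epsilon_1<1$ there is $A$ such that the following holds for all $n$, all $k\ge1$ and all $\eta\in(0,\frac12]$. If $\A$ is increasing and $\pp(E_{\epsilon_0}\in\A)\ge e^{-k}$, then there is $T\subseteq[n]$ with
\[|T|\le(k/\eta)^A\qquad\text{and}\qquad\pp(E_{\epsilon_1}\cup T\in\A)\ge1-\eta.\]
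\end{theorem}

The majority function shows that the density has to increase. The event of containing a fixed set shows that $T$ may need $\Omega(k)$ elements. To see the difficulty, consider the event of containing one of $e^k$ disjoint sets, each of which is contained in $E_{\epsilon_0}$ with probability $e^{-2k}$. No single coordinate changes its probability by a noticeable factor, so $T$ cannot be found by selecting the influential coordinates of $\A$.

\section{Related literature}

Several routes from the weak to the strong sense have been followed.
\begin{itemize}
\item {\it Larger groups and larger distance.} The weak sense for doubly transitive codes is due to \cite{KKMPSU}, and the symmetry assumption was relaxed in \cite{KCP}. The paper \cite{KKMPSU} reaches the strong sense for RM codes through the theorem of Bourgain and Kalai \cite{BK}, which uses the large group $GL_m(\F_2)$. It reaches it for BCH codes through their distance, which is of order at least $n/\log n$. Neither route is available for QR codes: the group $PSL_2(q)$ has polynomial size, and the known distance bound is of order $\sqrt n$. To our knowledge the strong sense was open for QR codes, and also for general affine-invariant codes.

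\item {\it Weights and nesting.} Pfister, Sprumont and Z\'emor \cite{PSZ} pass from bits to blocks on erasure channels using lower bounds on the supports of subcodes. On general symmetric channels, RM codes achieve capacity in the weak sense by \cite{RP} and in the strong sense by \cite{AS}; see also \cite{KKMPU,PR}. These proofs use shorter codes nested in the RM code, and the step to blocks uses its weight enumerator. H\k{a}z{\l}a, Samorodnitsky and Sberlo \cite{HSS} transfer erasure results to other channels at rates below capacity, and we use their inequality for Corollary~\ref{cor:main}.

\item {\it Entropy extraction and invariant subspaces.} The polarization proof of \cite{ASSV} shows that a random subspace with an invariant law and small spread is close to an invariant subspace, and then exploits the scarcity of invariant subspaces. We follow this strategy with a different lemma, which applies to random subspaces of small dimension and arbitrary spread. Its proof is the classical supermodularity argument behind the Harder--Narasimhan filtration \cite{HN}.

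\item {\it Influences.} For bounded $k$, a bounded set $T$ as in Theorem~\ref{boost} can be obtained from Friedgut's theorem \cite{Friedgut}. For rare events, the results of \cite{KLLM} give restrictions of probability $e^{-O(L)}$, where $L$ is the total influence divided by the probability. Since $L=\Omega(k)$ for an event of probability $e^{-k}$, this is not enough here. The last step of our proof applies a hypercontractive inequality to derivatives, as in \cite{KKL,Talagrand}. The new point is to do this for an extremal function supported on the event.

\item {\it Local correction.} The dual of a doubly transitive code of distance $d$ is locally correctable with $d-1$ queries. At constant rate, the general bound of Katz and Trevisan \cite{KT} on the number of queries is roughly logarithmic; see \cite{BS,BG} for affine-invariant codes with few queries. Theorem~\ref{main}(2) gives a bound larger than every power of $\log n$. It cannot be raised to a fixed power of $n$, because of the duals of lifted codes \cite{GKS}.
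\end{itemize}

Our proof has four steps: (1) by Theorem~\ref{boost}, erasing a small fixed set makes a given bit unrecoverable with high probability; (2) the codeword responsible for this lies, apart from another small fixed set, in $K(E_{\epsilon'})$; (3) the syndromes of vectors supported in $K(E_{\epsilon'})$ form a small random subspace with an invariant law, and localizing it produces $C'$; (4) a light word generates almost the whole space under any doubly transitive group.

\section{Set-up for the proof of Theorem 3.1}

\subsection{Derivatives and hypercontractivity}

We couple the sets $E_\epsilon$ in the usual way, so that they increase with $\epsilon$. For a real function $g$ on the subsets of $[n]$, let $\partial_ig(E)=g(E\cup\{i\})-g(E\setminus\{i\})$. We use the Margulis--Russo formula and the Poincar\'e inequality \cite{OD}:
\begin{gather}
\frac{d}{d\epsilon}\E g(E_\epsilon)=\sum_i\E\,\partial_ig(E_\epsilon)=\frac{\E[g(E_\epsilon)(|E_\epsilon|-\epsilon n)]}{\epsilon(1-\epsilon)},\label{russo}\\
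\E\,\Var\big(g(E_\epsilon)\mid E_\epsilon\cap T\big)\le\sum_{i\notin T}\E\,(\partial_ig(E_\epsilon))^2.\label{poincare}
\end{gather}

For $\epsilon<\epsilon^+$, let $Sg=\E[g(E_\epsilon)\mid E_{\epsilon^+}]$. Norms of $g$ are taken at density $\epsilon$, and norms of $Sg$ at density $\epsilon^+$. The operator $S^*S$ is the usual noise operator with correlation $\frac{\epsilon(1-\epsilon^+)}{\epsilon^+(1-\epsilon)}$. Hypercontractivity on the biased cube \cite[Chapter 10]{OD} therefore reads as follows.

\begin{theorem}\label{hyper}
For every $\gamma>0$ there is $p_\gamma<2$ such that $\|Sg\|_2\le\|g\|_p$ for all $n$, all $g$ and all $p\ge p_\gamma$, provided that $\epsilon$, $\epsilon^+-\epsilon$ and $1-\epsilon^+$ are at least $\gamma$.
\end{theorem}

\subsection{Known bounds on the error probabilities}

\begin{theorem}[\cite{KKMPSU,KCP}]\label{weak}
Fix $R<1$ and $0<\epsilon<1-R$. There is $c>0$ such that the following holds. Let $C$ have rate at most $R$ and be invariant under a transitive group. Suppose that all orbits of the stabilizer of a coordinate on the other coordinates have size at least $s$. Then $\Pb(C,\epsilon)=O(s^{-c})$.
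\end{theorem}

Indeed, these papers show that the increasing function $h(t)=\Pb(C,t)/t$ satisfies $\int_0^1h=R(C)$ and $h'\ge c_0h(1-h)\log s$. The first fact keeps $h(t)$ away from $1$ at a fixed $t\in(\epsilon,1-R)$, and one integrates the second from $\epsilon$ to $t$. For doubly transitive codes, $s=n-1$.

\begin{theorem}[Tillich--Z\'emor \cite{TZ}]\label{tz}
For $0<\epsilon<\epsilon'<1$ there is $c>0$ such that every nonzero code with $\PB(C,\epsilon')\le\frac12$ satisfies $\PB(C,\epsilon)\le e^{-c\,d(C)}$.
\end{theorem}

\begin{theorem}[\cite{Sam,HSS}]\label{sam}
For every code $C$ and $\epsilon\in(0,1)$,
\[\log_2\sum_{c\in C}(2^\epsilon-1)^{|\supp(c)|}\le\E\dim\big(C\cap\F_2^{E_\epsilon}\big).\]
\end{theorem}

\subsection{Localization of random subspaces}

Let $V$ be a random subspace of a finite vector space $M$. For $\theta>0$ and a subspace $X\subseteq M$, let
\[\Psi^V_\theta(X):=\E\dim(X\cap V)-\theta\dim X.\]
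Since $(X+Y)\cap V\supseteq(X\cap V)+(Y\cap V)$, this function is supermodular:
\[\Psi^V_\theta(X+Y)+\Psi^V_\theta(X\cap Y)\ge\Psi^V_\theta(X)+\Psi^V_\theta(Y).\]
Hence a sum of maximizers is a maximizer. Let $M_\theta(V)$ be the largest maximizer. It is a deterministic subspace that depends only on the law of $V$, and $M_\theta(gV)=gM_\theta(V)$ for every $g\in GL(M)$.

\begin{lemma}[Localization lemma]\label{local}
\leavevmode
\begin{enumerate}
\item $\dim M_\theta(V)\le\theta^{-1}\E\dim V$.
\item For every subspace $W$, we have $\pp(W\cap V\not\subseteq M_\theta(V))\le\theta\dim W$.
\item If the laws of $V$ and $V'$ are at total variation distance at most $\tau<\theta$, then $M_\theta(V')\subseteq M_{\theta-\tau}(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=M_\theta(V)$. The first claim follows from $\Psi^V_\theta(X)\ge\Psi^V_\theta(0)=0$. From $\Psi^V_\theta(X+W)\le\Psi^V_\theta(X)$ we get
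\[\E\big[\dim((X+W)\cap V)-\dim(X\cap V)\big]\le\theta\dim W.\]
The quantity in brackets is nonnegative, and it is at least $1$ when $W\cap V\not\subseteq X$. This proves the second claim.

For the third, let $X=M_{\theta-\tau}(V)$ and $Y=M_\theta(V')$. For any subspace $U$, the number $\dim(Y\cap U)-\dim(X\cap Y\cap U)$ lies between $0$ and $\dim Y-\dim(X\cap Y)$. With supermodularity, this gives
\begin{align*}
\Psi^V_{\theta-\tau}(X+Y)-\Psi^V_{\theta-\tau}(X)&\ge\Psi^V_{\theta-\tau}(Y)-\Psi^V_{\theta-\tau}(X\cap Y)\\
&\ge\Psi^{V'}_{\theta}(Y)-\Psi^{V'}_{\theta}(X\cap Y)\ge0.
\end{align*}
So $X+Y$ is a maximizer of $\Psi^V_{\theta-\tau}$, and $Y\subseteq X$.
\end{proof}

\section{Proof of Theorem 3.1}

The three subsections prove the three parts of the theorem. The first two are independent of each other.

\subsection{Proof of Theorem 3.1 (1)}

\subsubsection{Boosting rare events}

We replace the indicator of $\A$ by the function supported on $\A$ that comes closest to equality in the hypercontractive inequality. We show that this function is increasing and has small total influence. Its derivatives are then competitors in the same extremal problem, and this forces it to depend on few coordinates after smoothing.

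\begin{proof}[Proof of Theorem~\ref{boost}]
All implied constants depend only on $\epsilon_0$ and $\epsilon_1$.

\textbf{Parameters.} For $\kappa>1$ and $s\in\R$, let $m_s$ be the probability distribution on $\{0,1\}^2$ with
\[m_s(a,b)\propto e^{s(a+b)}\kappa^{ab}.\]
Its two coordinates have the same mean $\epsilon=\epsilon(s)$, which increases from $0$ to $1$ with $s$, and a positive correlation $\rho$. Let
\[\epsilon^+=\frac{\epsilon^2}{m_s(1,1)}\in(\epsilon,1),\qquad\beta=\frac{\epsilon}{\epsilon^+}=\pp(b=1\mid a=1).\]
Then $\rho=\frac{\beta-\epsilon}{1-\epsilon}\le\beta$. One can sample from $m_s$ by drawing a bit of mean $\epsilon^+$ and thinning it twice independently, each time keeping a $1$ with probability $\beta$. So if $S$ is the operator from density $\epsilon$ to density $\epsilon^+$ and $N=S^*S$, then
\[B_s(\varphi):=\sum_{E,E'}m_s^{\otimes n}(E,E')\varphi(E)\varphi(E')=\langle\varphi,N\varphi\rangle=\|S\varphi\|_2^2.\]

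Since $m_s(0,1)^2=m_s(0,0)m_s(1,1)/\kappa$, we have $m_s(1,1)\ge\epsilon-\kappa^{-1/2}$. We can therefore fix $\kappa$ so large that $\epsilon^+\le\epsilon_1$ whenever $\epsilon\in[\epsilon_0,\frac{\epsilon_0+\epsilon_1}{2}]$. This range of $\epsilon$ corresponds to a compact interval $[s_0,s_1]$. By compactness and Theorem~\ref{hyper}, we can fix $p<2$ such that on this whole interval
\begin{equation}\label{choicep}
B_s(\varphi)\le\|\varphi\|_p^2\ \text{ for all }\varphi,\qquad p-1>\max_s\beta.
\end{equation}

\textbf{The extremal problem.} Let $J(\varphi,s)=\log B_s(\varphi)-2\log\|\varphi\|_p$, where the norm is taken at density $\epsilon(s)$. Let $L=2k/(s_1-s_0)$. Choose $(\varphi,s)$ to maximize
\[J(\varphi,s)-L(s-s_0)\]
over $s\in[s_0,s_1]$ and over all nonzero $\varphi\ge0$ that vanish outside $\A$. A maximizer exists by homogeneity and compactness. Normalize it by $\|\varphi\|_p=1$, and put $\Gamma=B_s(\varphi)$.

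We have $J\le0$ everywhere. Also $B_{s_0}(1_\A)\ge\pp(E_{\epsilon_0}\in\A)^2$, which gives $J(1_\A,s_0)\ge-k$. Hence $s<s_1$, and so
\begin{equation}\label{envelope}
\frac{\partial J}{\partial s}(\varphi,s)\le L.
\end{equation}
The function $N\varphi$ is positive everywhere. If $\varphi$ vanished at a point of $\A$, raising this value to $t$ would increase $B_s$ by order $t$ and the norm by order $t^p$. So $\varphi>0$ on $\A$, and the Lagrange condition gives
\begin{equation}\label{EL}
N\varphi=\Gamma\varphi^{p-1}\quad\text{on }\A.
\end{equation}

\textbf{The maximizer is increasing.} Fix $i$. Let $\lambda\le1$ be the largest number such that $\varphi(E\cup\{i\})\ge\lambda\varphi(E)$ for all $E\not\ni i$. It is positive because $\A$ is increasing.

Fix $E\in\A$ with $i\notin E$. Apply $N$ to $\varphi$ in all coordinates other than $i$, and let $u$ and $v$ be the values of the result at $E$ and $E\cup\{i\}$. Then $v\ge\lambda u$, and
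\[N\varphi(E\cup\{i\})=(1-\beta)u+\beta v,\qquad N\varphi(E)=(1-\beta')u+\beta'v,\]
where $\beta'=\pp(b=1\mid a=0)<\beta$. If $v\ge u$, the ratio of these two numbers is at least $1$. If $v<u$, it is at least $1-\beta+\beta\lambda\ge\lambda^\beta$. By \eqref{EL}, we get $\varphi(E\cup\{i\})\ge\lambda^{\beta/(p-1)}\varphi(E)$ in both cases. This inequality is trivial for $E\notin\A$. Since $\beta/(p-1)<1$, the maximality of $\lambda$ forces $\lambda=1$.

\textbf{Its total influence is $O(k)$.} The logarithmic derivative of $m_s(a,b)$ in $s$ is $a+b-2\epsilon$. That of the first marginal is the conditional expectation of this given $a$, which is $(1+\rho)(a-\epsilon)$. Put $D=\E[\varphi(E_\epsilon)^p(|E_\epsilon|-\epsilon n)]$. By \eqref{EL}, $\varphi\cdot N\varphi=\Gamma\varphi^p$ everywhere, and so
\[\frac{\partial J}{\partial s}(\varphi,s)=2D-\frac{2(1+\rho)}{p}D.\]
By \eqref{choicep} and \eqref{envelope}, $D\le O(k)$. Let $b_i=\|\partial_i\varphi\|_p^p$. As $\varphi$ is increasing, $0\le(\partial_i\varphi)^p\le\partial_i(\varphi^p)$. So \eqref{russo} gives
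\begin{equation}\label{sumb}
\sum_ib_i\le\frac{D}{\epsilon(1-\epsilon)}=O(k).
\end{equation}

\textbf{The derivatives are competitors.} The function $\varphi_i(E)=1_{i\in E}\,\partial_i\varphi(E)$ satisfies $0\le\varphi_i\le\varphi$, so it vanishes outside $\A$. By the optimality of $\varphi$,
\[m_s(1,1)\,B_s(\partial_i\varphi)=B_s(\varphi_i)\le\Gamma\|\varphi_i\|_p^2\le\Gamma b_i^{2/p}.\]
Let $\psi=S\varphi$. Then $\|\psi\|_2^2=\Gamma$ and $\partial_i\psi=\beta S\partial_i\varphi$. Therefore
\begin{equation}\label{derpsi}
\|\partial_i\psi\|_2^2\le\epsilon_0^{-2}\,b_i^{2/p}\,\|\psi\|_2^2.
\end{equation}

\textbf{Conclusion.} Let $T=\{i\mid b_i>\tau\}$. By \eqref{poincare}, \eqref{sumb} and \eqref{derpsi},
\[\E\,\Var(\psi\mid E_{\epsilon^+}\cap T)\le O\big(k\tau^{2/p-1}\big)\|\psi\|_2^2.\]
A choice $\tau=(\eta/k)^{O(1)}$ makes the right side at most $\eta\|\psi\|_2^2$. Then $|T|=O(k/\tau)=(k/\eta)^{O(1)}$. There is a value of $E_{\epsilon^+}\cap T$ conditionally on which $\E\psi^2>0$ and $\Var(\psi)\le\eta\,\E\psi^2$. Under this conditioning, the Cauchy--Schwarz inequality gives
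\[\pp(\psi>0)\ge\frac{(\E\psi)^2}{\E\psi^2}\ge1-\eta.\]
If $\psi(E_{\epsilon^+})>0$, then $E_{\epsilon^+}$ has a subset in $\A$, and so it lies in $\A$. As $\A$ is increasing and $\epsilon^+\le\epsilon_1$, we conclude that $\pp(E_{\epsilon_1}\cup T\in\A)\ge1-\eta$.
\end{proof}

\subsubsection{Erasing a small set has a local effect}

Let $H:\F_2^n\to\F_2^n/C$ be the syndrome map, and let $\rk(E)=\dim H(\F_2^E)$. For $i\in E$, we have $i\in K(E)$ if and only if $\partial_i\rk(E)=0$.

\begin{lemma}\label{effect}
For $0<\epsilon_1<\epsilon'<1$ there is $A$ such that the following holds. For every code $C$ and every nonempty $T_1\subseteq[n]$, there is $T_2\supseteq T_1$ with $|T_2|\le(2|T_1|)^A$ and
\[\pp\big(K(E_{\epsilon_1}\cup T_1)\subseteq K(E_{\epsilon'})\cup T_2\big)\ge\tfrac78.\]
\end{lemma}

\begin{proof}
Let $g(E)=|T_1|+\rk(E\setminus T_1)-\rk(E\cup T_1)$, which lies in $[0,|T_1|]$. For $i\notin T_1$, submodularity of the rank gives
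\[\partial_ig(E)=\partial_i\rk(E\setminus T_1)-\partial_i\rk(E\cup T_1)\in\{0,1\}.\]
Let $\gamma=(\epsilon'-\epsilon_1)/3$. By \eqref{russo} and the mean value theorem, there are $t\in[\epsilon_1,\epsilon_1+\gamma]$ and $t'\in[\epsilon'-\gamma,\epsilon']$ such that the numbers $b_i=\E\,\partial_ig(E_t)+\E\,\partial_ig(E_{t'})$ have sum at most $2|T_1|/\gamma$.

Suppose that $i\notin T_1$ lies in $K(E_{\epsilon_1}\cup T_1)\setminus K(E_{\epsilon'})$. Then $i\in E_{\epsilon_1}\subseteq E_{\epsilon'}$, and we have $\partial_i\rk(E_{\epsilon_1}\cup T_1)=0$ and $\partial_i\rk(E_{\epsilon'})=1$. Since $\partial_i\rk$ is decreasing, it follows that $\partial_ig(E_t)=\partial_ig(E_{t'})=1$. Let $S$ be the operator from density $t$ to density $t'$. By the Cauchy--Schwarz inequality and Theorem~\ref{hyper}, this event has probability at most
\[\|S\partial_ig\|_2\;b_i^{1/2}\le b_i^{1/p+1/2}\]
for a constant $p<2$. Take $T_2=T_1\cup\{i\mid b_i>\tau\}$. The inclusion in the lemma then fails with probability at most $2|T_1|\tau^{1/p-1/2}/\gamma$. This is at most $1/8$ for a choice $\tau=(2|T_1|)^{-O(1)}$, and $|T_2|\le|T_1|+2|T_1|/(\gamma\tau)$.
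\end{proof}

\subsubsection{Constructing the invariant supercode}

Let $\epsilon_1=(\epsilon+\epsilon')/2$. The event $\{1\in K(E)\}$ is increasing, and by transitivity it has probability at least $e^{-k}$ at density $\epsilon$. Theorem~\ref{boost} gives a set $T_1\ni1$ of size $k^{O(1)}$ with $\pp(1\in K(E_{\epsilon_1}\cup T_1))\ge7/8$. Let $T_2$ be given by Lemma~\ref{effect}, so that $|T_2|=k^{O(1)}$. Define
\[V=H\big(\F_2^{K(E_{\epsilon'})}\big),\qquad W=H\big(\F_2^{T_2}\big).\]
With probability at least $3/4$, there is a codeword $c$ with $c_1=1$ that is supported in $K(E_{\epsilon'})\cup T_2$. Let $u$ be its part on $T_2$. Then $u\ne0$, and $Hu=H(c-u)$ lies in $W\cap V$.

Let $\theta=1/(2|T_2|)$ and $C'=H^{-1}(M_\theta(V))$. The group $G$ acts linearly on $\F_2^n/C$ and preserves the law of $V$, so $C'$ is $G$-invariant. By Lemma~\ref{local}(1),
\[\dim C'-\dim C\le2|T_2|\,\E|K(E_{\epsilon'})|=2|T_2|\,n\,\Pb(C,\epsilon').\]
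By Lemma~\ref{local}(2), $W\cap V\subseteq M_\theta(V)$ with probability at least $1/2$. So with positive probability the word $u$ exists and lies in $C'$. As $C'$ is deterministic, $d(C')\le|T_2|$. This proves Theorem~\ref{main}(1).

\subsection{Proof of Theorem 3.1 (2): From a light word to a rate close to one}

In this subsection we consider sequences of codes of length $n\to\infty$ and drop the index. A nonzero word is \emph{light} if its weight $w$ satisfies $\log w=O((\log n)^{1/10})$ along the sequence. By passing to subsequences, it suffices to prove that
\begin{equation}\label{goal}
\text{a doubly transitive code with a light word has rate }1-o(1).
\end{equation}
We will use repeatedly that such a code has dimension at least $n/w$, because the images of the word cover all coordinates. The main case is that of affine groups in characteristic $2$.

\subsubsection{Interpolation with few Frobenius powers}

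For $x\in\F_{2^r}$ and $I\subseteq\Z/r\Z$, write $x^I=\prod_{i\in I}x^{2^i}$.

\begin{lemma}\label{interp}
Let $\ell\to\infty$ with $\ell=O(r^{1/10})$. Let $\Sigma\subseteq\F_{2^r}\setminus\{0\}$ be nonempty, with $4(|\Sigma|+1)\le2^\ell$. Let $I$ be a uniformly random subset of $\Z/r\Z$ of size $128\ell^3$. With probability $1-o(1)$, there is $I'\subseteq I$ with $\sum_{x\in\Sigma}x^{I'}\neq0$.
\end{lemma}

\begin{proof}
We draw the elements of $I$ independently; they are distinct with probability $1-o(1)$. It suffices to find a linear combination of the monomials $x^{I'}$, $I'\subseteq I$, that is nonzero at exactly one point of $\Sigma$.

\textbf{One round.} Suppose that $|\Sigma|\ge2$, and draw $32\ell^2$ indices $i_1,i_2,\dots$. Work in the space of functions $\Sigma\to\F_{2^r}$. Let $F_0$ be the constants, and let $F_j=F_{j-1}+x^{2^{i_j}}F_{j-1}$. We claim that with probability at least $1/2$, some $F_j$ contains a nonzero function whose support has size at most $|\Sigma|/2$.

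For a nonzero subspace $F$ and a nowhere vanishing function $y$, let
\[\delta_F(y)=\frac{\dim(F+yF)}{\dim F}-1=1-\frac{\dim(F\cap yF)}{\dim F}.\]
The triangle inequality for the subspace distance gives $\delta_F(yy')\le\delta_F(y)+\delta_F(y')$. Since $\delta\le\log_2(1+\delta)$ on $[0,1]$, we have
\[\sum_j\delta_{F_{j-1}}\big(x^{2^{i_j}}\big)\le\log_2|\Sigma|\le\ell.\]
Let $\bar\delta_F$ be the average of $\delta_F(x^{2^i})$ over $i\in\Z/r\Z$. Taking expectations gives $\E\sum_j\bar\delta_{F_{j-1}}\le\ell$. By Markov's inequality, with probability at least $1/2$ one of the spaces $F=F_{j-1}$ has $\bar\delta_F\le1/(16\ell)$. Fix such an $F$. By averaging, there are $\ell$ cyclically consecutive indices $i,\dots,i+\ell-1$ whose values $\delta_F(x^{2^{i+j}})$ sum to at most $1/16$. Put $y=x^{2^i}$. Binary expansion of the exponent gives
\begin{equation}\label{almostinv}
\delta_F(y^a)\le\tfrac1{16}\qquad\text{for }0\le a<2^\ell.
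\end{equation}

Let $V=y^aF$ with $a$ uniform in this range. The laws of $V$ and $yV$ are at total variation distance at most $2^{-\ell}$. Let $X_j=M_{\theta_j}(V)$, where $\theta_j=\frac12-j2^{-\ell}$ and $0\le j\le|\Sigma|+1$. By Lemma~\ref{local}(3), both $X_j$ and $yX_j$ lie in $X_{j+1}$. Two consecutive spaces in this chain coincide. So there is $\theta\in[\frac14,\frac12]$ such that $X=M_\theta(V)$ satisfies $yX=X$. As $y$ is injective on $\Sigma$, the space $X$ consists of all functions supported on some subset of $\Sigma$.

Let $f=\dim(X\cap F)$, which also equals $\dim(X\cap y^aF)$ for every $a$. By \eqref{almostinv},
\[f-\theta\dim X=\Psi^V_\theta(X)\ge\Psi^V_\theta(F)\ge\big(\tfrac{15}{16}-\theta\big)\dim F.\]
Hence $f>0$. Using $f\le\dim F$, we also get $\theta(\dim X-f)\le\frac1{16}\dim F$. So $X\cap F$ is a nonzero subspace of codimension at most $|\Sigma|/4$ in the coordinate space $X$. By the Singleton bound, it contains a nonzero function with support of size at most $\lfloor|\Sigma|/4\rfloor+1\le|\Sigma|/2$. This proves the claim.

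\textbf{Iteration.} Run $4\ell$ rounds with fresh indices. After each success, replace $\Sigma$ by the support of the function found. By the Chernoff bound, with probability $1-o(1)$ the set is reduced to one point. The rounds use disjoint indices, so the product of the functions found is a linear combination of the monomials $x^{I'}$, $I'\subseteq I$. It is nonzero at exactly one point of the original set.
\end{proof}

\subsubsection{Affine groups}

A finite doubly transitive group is either affine or almost simple \cite{Cameron}. In the affine case, the coordinates form a vector space $U$ over a prime field, $G$ contains the translations, and the stabilizer $G_0\subseteq GL(U)$ is transitive on the nonzero vectors.

\begin{lemma}\label{affine}
Statement \eqref{goal} holds for affine groups.
\end{lemma}

\begin{proof}
Suppose first that $|U|$ is odd. Over $\overline{\F}_2$, a translation-invariant code is spanned by characters of $U$. The group $G_0$ has as many orbits on characters as on vectors, so it is transitive on the nontrivial characters. As $\dim C>1$, we get $\dim C\ge n-1$.

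\textbf{A cyclic subgroup.} Now let $n=2^m$. By Hering's theorem \cite[Appendix 1]{Liebeck}, for large $m$ the group $G_0$ either lies in $\Gamma L_1(2^m)$ or contains one of $SL_d(q)$ with $d\ge2$, $Sp_{2d}(q)$ or $G_2(q)$. Here $q$ is even, and $n$ equals $q^d$, $q^{2d}$ or $q^6$ respectively.

In each case there are an integer $r\ge m/6$, a subgroup $\Lambda\subseteq\F_{2^r}^*$ of index $e\le m$, and a decomposition $U=U_+\oplus U_-\oplus U_0$ with the following properties. The summands $U_+\ne0$ and $U_-$ are vector spaces over $\F_{2^r}$, and for each $\lambda\in\Lambda$ the group $G_0$ contains the map acting as $(\lambda,\lambda^{-1},1)$ on the three summands.
\begin{itemize}
\item Inside $\Gamma L_1(2^m)$, take $U_+=U$ and $\Lambda=G_0\cap\F_{2^m}^*$, which has at least $(2^m-1)/m$ elements.
\item For $SL_d(q)$ and $Sp_{2d}(q)$, take the diagonal subgroup of $SL_2(q^{\lfloor d/2\rfloor})$ and of $SL_2(q^d)$ respectively.
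\item The group $G_2(q)$ contains $SL_3(q)$, acting on the sum of the natural module and its dual. Take the matrices $\mathrm{diag}(\lambda,\lambda^{-1},1)$.
\end{itemize}

\textbf{Leading monomials.} Choose $\F_{2^r}$-coordinates on $U_+$ and $U_-$, and $\F_2$-coordinates on $U_0$. Let $x$ be the first coordinate of $U_+$. By a \emph{variable} we mean a $2^i$-th power, $i\in\Z/r\Z$, of a coordinate of $U_\pm$, or a coordinate of $U_0$. There are $m$ variables $\xi_1,\dots,\xi_m$. They are additive functions, and $\lambda\in\Lambda$ multiplies them by $\lambda^{2^i}$, $\lambda^{-2^i}$ or $1$. The square-free monomials $\xi^J$, $J\subseteq[m]$, form a basis of the functions $U\to\F_{2^r}$.

Let $D$ be the space of functions $g:U\to\F_{2^r}$ that sum to zero on the support of every codeword. It is $G$-invariant and has dimension $n-\dim C$. For $v\in U$, we have $g(\cdot+v)=\sum_J\xi^J(v)\,\partial^Jg$, where $\partial^J$ is the formal derivative in the square-free basis. The functions $\xi^J$ are linearly independent, so $D$ is closed under all formal derivatives.

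Order the monomials first by degree and then lexicographically, with the variables $x^{2^i}$ smaller than all others. Let $\Delta$ be the set of leading monomials of the nonzero elements of $D$. Then $|\Delta|=\dim D$, and $\Delta$ is closed under taking divisors. We must show that $|\Delta|=o(2^m)$.

Let $c$ be a light word, of weight $w$. Under a uniform element of $G$, two given points of its support receive the same value of $x$ with probability at most $2^{-r}$. A given point receives the value $0$ with probability $2^{-r}$. Since $w^2<2^r$, we may assume that $x$ is injective and nonzero on $\supp(c)$. Let $\Sigma=x(\supp(c))$, and choose $\ell=\Theta(r^{1/10})$ with $4(w+1)\le2^\ell$. Put $h=128\ell^3=O(r^{0.3})$.

Call a set $I\subseteq\Z/r\Z$ of size $h$ \emph{good} if it satisfies the conclusion of Lemma~\ref{interp} and its elements are at pairwise cyclic distance at least $r^{0.35}$. A uniformly random $I$ is good with probability $1-o(1)$, because $h^2r^{0.35}=o(r)$.

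\textbf{If $I$ is good, then $x^I\notin\Delta$.} Suppose that $g\in D$ has leading monomial $x^I$. As $|\Lambda|$ is odd, we may project $g$ on an eigenspace of $\Lambda$ and assume that all its monomials have the same character as $x^I$. Take one of these monomials. It has degree at most $h$, and it gives a relation
\[e\Big(\sum_{i\in I}2^i-\sum_{j}\pm2^{i_j}\Big)\equiv0\pmod{2^r-1},\]
where the second sum has one term for each of its variables from $U_\pm$.

Let $b=\lceil\log_2(4eh)\rceil$. Place the at most $2h$ exponents on the cycle $\Z/r\Z$, and split them into clusters at all gaps of length at least $b$. A cluster has diameter at most $2hb<r^{0.35}$, so it contains at most one element of $I$. After multiplying the relation by a power of $2$, we may assume that all exponents lie in $[0,r-b]$. The left side then has absolute value at most $2^{r-1}$, so it vanishes as an integer. If the lowest cluster ends at $a$, then its signed sum is divisible by $2^{a+b}$ and is smaller than this in absolute value. So this sum vanishes, and by induction the sum of every cluster vanishes.

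Each of the $h$ clusters that meet $I$ therefore contains one of the at most $h$ exponents $i_j$. So it contains exactly one, which equals the element of $I$ and carries the sign $+$. Our monomial is thus a product over $i\in I$ of $2^i$-th powers of coordinates of $U_+$. Among such products $x^I$ is the smallest. As it is also the leading monomial, $g$ is a scalar multiple of $x^I$. Taking derivatives, we get $x^{I'}\in D$ for all $I'\subseteq I$. This contradicts the goodness of $I$.

\textbf{Conclusion.} Choose a monomial uniformly at random. With probability $1-o(1)$ it contains at least $h$ of the variables $x^{2^i}$. In that case choose $h$ of them at random. By symmetry, their index set $I$ is uniform. If $I$ is good, the monomial is not in $\Delta$. Hence $|\Delta|=o(2^m)$.
\end{proof}

\subsubsection{Almost simple groups}

By the classification \cite[Section 7.4]{Cameron}, an almost simple doubly transitive group of large degree contains one of the groups treated below, in its standard doubly transitive action. Let $c\in C$ be a light word, of weight $w$.

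\textbf{The groups $A_n$, $PSL_2(2^a)$, $Sz(q)$, $PSU_3(q)$ and ${}^2G_2(q)$.} For these groups, the permutation module over $\overline{\F}_2$ has a composition factor of dimension $n-O(n^{5/6})$. For $A_n$ and for the groups defined in characteristic $2$, this factor has dimension at least $n-2$ \cite{Mortimer}. For $PSU_3(q)$ with $q$ odd, its dimension is $q^3-O(q^2)$ \cite{Hiss}. For ${}^2G_2(q)$, it is $q^3-O(q^{5/2})$ \cite{LM}. In the last two cases $n=q^3+1$. So $C$ has either dimension or codimension $O(n^{5/6})$, and the first option contradicts $\dim C\ge n/w$.

\textbf{The group $PSL_2(q)$ with $q$ odd.} We use the classical square-root argument \cite{MS}. Delete the coordinate $\infty$. The resulting code on $\F_q$ is invariant under translations and under multiplication by nonzero squares. Moving $c$ on or off $\infty$ gives a word $c'$ of this code of odd weight at most $w$.

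Suppose that this code has dimension less than $q-1$. Then the Fourier transform of $c'$ over $\overline{\F}_2$ vanishes on one of the two orbits of the squares on the nontrivial additive characters. For a nonsquare $\nu$, the transform of $c''(x)=c'(\nu x)$ vanishes on the other orbit. So the convolution $c'*c''$ is the all-one vector, and $w^2\ge q$. This is a contradiction.

\textbf{The group $PSL_d(q)$ with $d\ge3$.} Take a flag of projective subspaces $\Omega_d\supset\Omega_{d-1}\supset\cdots$, where $\Omega_d$ is the set of all coordinates. Let $C_j$ be the restriction of $C$ to $\Omega_j$. It is invariant under $PSL_j(q)$. For $j\ge3$, its words that vanish on $\Omega_{j-1}$ form a code $C_j^0$ on the affine space $\Omega_j\setminus\Omega_{j-1}$. This code is invariant under the doubly transitive group $ASL_{j-1}(q)$, and
\[\dim C_j=\dim C_j^0+\dim C_{j-1}.\]
Fix $\eta>0$, and consider the boundedly many $j$ with $|\Omega_j|\ge\eta n$. For large $n$, they satisfy $j\ge3$. An image of $c$ gives a word $c'\in C_j$ that meets the affine space. The translations of the affine space fix $\Omega_{j-1}$ pointwise, and one of them, say $t$, moves $c'$. Then $c'+tc'$ is a light word of $C_j^0$. By Lemma~\ref{affine}, $\dim C\ge(1-\eta-o(1))n$. Now let $\eta\to0$.

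\textbf{The group $Sp_{2m}(2)$.} The coordinates form the set $\Omega^{(m)}$ of quadratic forms $Q$ of a fixed type that polarize to the symplectic form. Fix a vector $v\ne0$, and split $\Omega^{(m)}=\Omega_0\cup\Omega_1$ according to the value of $Q(v)$. Let $P$ be the stabilizer of $v$, and let $P_0\subseteq P$ be the subgroup acting trivially on $v^\perp/v$. Let $t$ be the transvection along $v$. It is central in $P$, and it sends $Q$ to $Q+(Q(v)+1)\langle\cdot,v\rangle$.
\begin{itemize}
\item A form in $\Omega_0$ descends to $v^\perp/v$. This gives a two-to-one map $\Omega_0\to\Omega^{(m-1)}$. The group $P_0$ preserves each fiber, and $t$ exchanges its two points.
\item A form in $\Omega_1$ is fixed by $t$ and is determined by its restriction to $v^\perp$. This makes $\Omega_1$ an affine space over $(v^\perp/v)^*$. On it, $P_0$ induces the translations and $P$ is doubly transitive.
\end{itemize}
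Let $C^t$ be the subcode fixed by $t$. Let $C_1=(1+t)C$, viewed as an $Sp_{2m-2}(2)$-invariant code on $\Omega^{(m-1)}$, and let $C_2$ be the restriction of $C^t$ to $\Omega_1$. Since $(1+t)C$ lies in $C^t$ and vanishes on $\Omega_1$,
\[\dim C=\dim C_1+\dim C^t\ge2\dim C_1+\dim C_2.\]
The conjugates of $t$ generate the group, so some image of $c$ is moved by $t$. Hence $C_1$ has a light word. Next, take an image $c'$ of $c$ that meets $\Omega_1$, and an element $u\in P_0$ that moves its restriction to $\Omega_1$. The word $c'+uc'$ is constant on the fibers, so it lies in $C^t$. Hence $C_2$ has a light word, and it has rate $1-o(1)$ by Lemma~\ref{affine}. As $|\Omega_0|=(\frac12+o(1))n$, we obtain
\[1-R(C)\le\tfrac12\big(1-R(C_1)\big)+o(1).\]
Iterating $j$ times gives $1-R(C)\le2^{-j}+o(1)$ for every fixed $j$.

This completes the proof of \eqref{goal} and of Theorem~\ref{main}(2).

\subsection{Proof of Theorem 3.1 (3): From the bit-error to the block-error probability}\label{sec:three}

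Choose $\epsilon<\epsilon_1<\epsilon_2<1-\limsup R(C_j)$. Suppose that $\Pb(C_j,\epsilon_1)\ge n_j^{-2}$ for infinitely many $j$. Apply part (1) to the pair $(\epsilon_1,\epsilon_2)$ with $k=2\log n_j$. By Theorem~\ref{weak}, we obtain doubly transitive codes $C_j'$ with
\[d(C_j')\le(2\log n_j)^A,\qquad R(C_j')\le R(C_j)+(2\log n_j)^A\,O(n_j^{-c}).\]
This contradicts part (2). Hence $\PB(C_j,\epsilon_1)\le1/n_j$ for large $j$. Theorem~\ref{tz} now gives
\[\epsilon^{d(C_j)}\le\PB(C_j,\epsilon)\le e^{-\Omega(d(C_j))},\]
and $d(C_j)\to\infty$ by part (2). This proves Theorem~\ref{main}(3).

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The restriction of a uniform codeword to $E$ is uniform exactly when no nonzero word of $C_j^\perp$ is supported in $E$. The dual codes are doubly transitive with limiting rate $1-R$, so the first claim follows from Theorem~\ref{main}(3).

For the second, let $\epsilon=\log_2(1+z)<1-R$. Parts (2) and (3) of Theorem~\ref{main} give
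\[\E\dim\big(C_j\cap\F_2^{E_\epsilon}\big)\le n_j\PB(C_j,\epsilon)\to0,\]
and we apply Theorem~\ref{sam}.

By the union-Bhattacharyya bound, the block-error probability on the binary symmetric channel is at most the sum in the second claim with $z=2\sqrt{\delta(1-\delta)}$. The condition on $\delta$ says exactly that $z<2^{1-R}-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
Let $s_j$ be the order of $2$ modulo $n_j$. A binary cyclic code of odd length is also invariant under $i\mapsto2i$, so Theorem~\ref{weak} applies with $s=s_j$. Let $\epsilon<1-\lim R(C_j)$, and suppose that $\Pb(C_j,\epsilon)\ge n_j^{-2}$ infinitely often. Theorem~\ref{main}(1) gives cyclic codes $C'_j\supseteq C_j$ containing a nonzero word $u$ of weight at most $(2\log n_j)^A$, with
\[\dim(C'_j/C_j)\le n_j^{1-\Omega(1)}<s_j.\]
Apart from $x-1$, all irreducible factors of $x^{n_j}-1$ have degree $s_j$. So $\dim(C_j'/C_j)\le1$, and the sum of $u$ and its cyclic shift is a nonzero word of $C_j$. This contradicts the assumption on $d(C_j)$. Hence $\PB(C_j,\epsilon)\le1/n_j$ for large $j$.
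\end{proof}

\section{Strong capacity beyond erasures and a conjecture}\label{sec:conj}

We do not prove the strong capacity result on the binary symmetric channel. For QR codes, Corollary~\ref{cor:main} gives a vanishing block-error probability for error parameters up to about $0.0449$, whereas capacity would allow about $0.110$.

\begin{conjecture}
Let $(C_j)$ be doubly transitive codes with lengths tending to infinity and rates converging to $R$. Then their block-error probability tends to $0$ on every binary symmetric channel of capacity larger than $R$.
\end{conjecture}

Theorem~\ref{main}(2) does not depend on the channel. It shows that the obstruction of Remark~\ref{obstruction} cannot give a counterexample. Our proof of Theorem~\ref{main}(1) uses that the loss of a bit is an increasing event in the erasure pattern, whereas the wrong decoding of a bit need not be an increasing event in the error pattern. Finding a version of Theorem~\ref{boost} that applies to such events is an open problem.

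\begin{thebibliography}{99}

\bibitem{AS} E. Abbe and C. Sandon, \emph{A proof that Reed-Muller codes achieve Shannon capacity on symmetric channels}, Proc. FOCS, 2023, 177--193.

\bibitem{ASSV} E. Abbe, C. Sandon, V. Shashkov and M. Viazovska, \emph{Polynomial Freiman-Ruzsa, Reed-Muller codes and Shannon capacity}, arXiv preprint, 2024.

\bibitem{BS} E. Ben-Sasson and M. Sudan, \emph{Limits on the rate of locally testable affine-invariant codes}, Proc. RANDOM, 2011.

\bibitem{BG} A. Bhattacharyya and S. Gopi, \emph{Lower bounds for constant query affine-invariant LCCs and LTCs}, Proc. CCC, 2016.

\bibitem{BK} J. Bourgain and G. Kalai, \emph{Influences of variables and threshold intervals under group symmetries}, Geom. Funct. Anal. \textbf{7} (1997), 438--461.

\bibitem{Cameron} P. J. Cameron, \emph{Permutation groups}, Cambridge University Press, 1999.

\bibitem{Friedgut} E. Friedgut, \emph{Boolean functions with low average sensitivity depend on few coordinates}, Combinatorica \textbf{18} (1998), 27--35.

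\bibitem{GKS} A. Guo, S. Kopparty and M. Sudan, \emph{New affine-invariant codes from lifting}, Proc. ITCS, 2013.

\bibitem{HN} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212} (1975), 215--248.

\bibitem{HSS} J. H\k{a}z{\l}a, A. Samorodnitsky and O. Sberlo, \emph{On codes decoding a constant fraction of errors on the BSC}, Proc. STOC, 2021, 1479--1488.

\bibitem{Hiss} G. Hiss, \emph{Hermitian function fields, classical unitals, and representations of 3-dimensional unitary groups}, Indag. Math. \textbf{15} (2004), 223--243.

\bibitem{IU} K. Ivanov and R. Urbanke, \emph{Capacity-achieving codes: a review on double transitivity}, arXiv:2010.15453, 2020.

\bibitem{KKL} J. Kahn, G. Kalai and N. Linial, \emph{The influence of variables on Boolean functions}, Proc. FOCS, 1988, 68--80.

\bibitem{KT} J. Katz and L. Trevisan, \emph{On the efficiency of local decoding procedures for error-correcting codes}, Proc. STOC, 2000, 80--86.

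\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, \emph{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. \textbf{37} (2024), 245--279.

\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. \c{S}a\c{s}o\u{g}lu and R. Urbanke, \emph{Reed-Muller codes achieve capacity on erasure channels}, IEEE Trans. Inform. Theory \textbf{63} (2017), 4298--4316.

\bibitem{KKMPU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister and R. Urbanke, \emph{Comparing the bit-MAP and block-MAP decoding thresholds of Reed-Muller codes on BMS channels}, Proc. ISIT, 2016, 1755--1759.

\bibitem{KCP} S. Kumar, R. Calderbank and H. D. Pfister, \emph{Beyond double transitivity: capacity-achieving cyclic codes on erasure channels}, Proc. IEEE Information Theory Workshop, 2016.

\bibitem{LM} P. Landrock and G. O. Michler, \emph{Principal 2-blocks of the simple groups of Ree type}, Trans. Amer. Math. Soc. \textbf{260} (1980), 83--111.

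\bibitem{Liebeck} M. W. Liebeck, \emph{The affine permutation groups of rank three}, Proc. London Math. Soc. (3) \textbf{54} (1987), 477--516.

\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The theory of error-correcting codes}, North-Holland, 1977.

\bibitem{Mortimer} B. Mortimer, \emph{The modular permutation representations of the known doubly transitive groups}, Proc. London Math. Soc. (3) \textbf{41} (1980), 1--20.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.

\bibitem{PR} H. D. Pfister and G. Reeves, \emph{From symmetry to capacity: nested codes on binary memoryless symmetric channels}, arXiv:2504.15394, 2025.

\bibitem{PSZ} H. D. Pfister, O. Sprumont and G. Z\'emor, \emph{From bit to block: decoding on erasure channels}, arXiv:2501.05748, 2025.

\bibitem{RP} G. Reeves and H. D. Pfister, \emph{Reed-Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity}, IEEE Trans. Inform. Theory \textbf{70} (2024), 920--949.

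\bibitem{Sam} A. Samorodnitsky, \emph{An improved bound on $\ell_q$ norms of noisy functions}, arXiv preprint, 2020.

\bibitem{Shannon} C. E. Shannon, \emph{A mathematical theory of communication}, Bell System Tech. J. \textbf{27} (1948), 379--423.

\bibitem{Talagrand} M. Talagrand, \emph{On Russo's approximate zero-one law}, Ann. Probab. \textbf{22} (1994), 1576--1587.

\bibitem{TZ} J.-P. Tillich and G. Z\'emor, \emph{Discrete isoperimetric inequalities and the probability of a decoding error}, Combin. Probab. Comput. \textbf{9} (2000), 465--479.

\end{thebibliography}

\end{document}
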